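\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bs}{\boldsymbol s}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bm}{\boldsymbol m}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\smax}{smax}

\title{Contextual Bilateral Trade at Every Confidence Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

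\begin{document}
\maketitle

\begin{abstract}
Cosson, Fusco, Gupta, Leonardi, Paes Leme, and Russo proved by a minimax argument that contextual bilateral trade with one-bit feedback admits expected regret $2^{12}\sqrt d+1$. We strengthen their theorem in two ways. First, we give an explicit algorithm with expected regret $684\sqrt d$ and $O(d^2)$ operations per round. Second, we show that the best regret that can be guaranteed with probability $1-\eta$ is
\[
 \Theta\bigl(\sqrt d+\min\{\log(1/\eta),\,d\log T\}\bigr)
\]
for all $d\ge3$, $T\ge d^5$, and $0\le\eta\le1/4$. Thus regret $O(\sqrt d)$ is attainable with probability $1-e^{-\sqrt d}$, while the optimal deterministic regret is $\Theta(d\log T)$. The method behind the lower bound also disproves the translative plank conjecture of Makai and Pach (1983) in every dimension $d\ge3$.
\end{abstract}

\section{Introduction}

A broker who sees only whether a deal went through learns little from a failure. The price may have been too low, it may have been too high, or there may have been no acceptable price. The known horizon-independent algorithms cope by posting random prices, and their guarantees hold on average. We ask how reliable such a broker can be, and we answer by relating the question to a covering problem in discrete geometry.

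\textbf{Contextual bilateral trade.} A seller and a buyer hold fixed hidden vectors $\bs,\bb$ in the Euclidean unit ball $\Ball^d$. Round $t$ begins with a public context $\bx_t\in\Ball^d$, which determines the private values $S_t=\bx_t^\top\bs$ and $B_t=\bx_t^\top\bb$. The broker posts a price $p_t$ and sees only $Y_t=\mathbf 1\{S_t\le p_t\le B_t\}$. The available gain, the loss, and the regret are
\[
 G_t=(B_t-S_t)_+,\qquad \ell_t=G_t(1-Y_t),\qquad \Reg_T=\sum_{t\le T}\ell_t .
\]
Cosson et al.~\cite{CFG26b} proved that $\E\Reg_T\le2^{12}\sqrt d+1$ is achievable, which is optimal in order. Each round of their algorithm uses a lottery supplied by a minimax theorem, and they claim no efficient implementation. Their bound concerns only the mean, so at confidence $1-\eta$ it gives $O(\sqrt d/\eta)$. Can the rate $\sqrt d$ be attained efficiently, with high probability, or with certainty?

\textbf{Translative plank covering.} A \emph{plank} of width $w$ is the closed region between two parallel hyperplanes at distance $w$. If $\bb-\bs$ is known, a failed trade excludes a plank of candidates for $\bs$. The adversary chooses its direction and the broker chooses its position. Makai and Pach~\cite{MP83} conjectured that any sequence of planks in $\R^d$ with infinite total width can be translated to cover $\R^d$, and proved this for $d=2$. Does it hold in higher dimensions?

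\subsection{Results}

\paragraph{Guarantees at every confidence level.} Let $\mathcal R(d,T,\eta)$ be the infimum of all $\rho$ for which some broker ensures $\Prob(\Reg_T>\rho)\le\eta$ against every hidden pair and every context strategy. We read $\log(1/0)$ as $\infty$.

\begin{theorem}[Main theorem]\label{thm:main}
For $d\ge3$, $T\ge d^5$, and $0\le\eta\le1/4$,
\[
 \mathcal R(d,T,\eta)=\Theta\bigl(\sqrt d+\min\{\log(1/\eta),\,d\log T\}\bigr),
\]
with absolute implied constants. In the same range of $d$ and $T$, the optimal regret of a deterministic broker is $\Theta(d\log T)$. The upper bounds hold for all $d\ge1$ and $T\ge2$.
\end{theorem}

\paragraph{An efficient algorithm.} We also attain the optimal order of expected regret with an explicit rule that makes at most one rank-one update per round. Table~\ref{tab:results} compares the guarantees.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
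\begin{tabular}{llll}
\hline
Result & Regret & Guarantee & Work per round\\
\hline
Cosson et al.~\cite{CFG26a} & $O(d\,6^d)$ & in expectation & ---\\
Cosson et al.~\cite{CFG26b} & $4096\sqrt d+1$ & in expectation & ---\\
Theorem~\ref{thm:efficient} & $684\sqrt d$ & in expectation & $O(d^2)$\\
Theorem~\ref{thm:tail} & $O(\sqrt d+\log(1/\eta))$ & with probability $1-\eta$ & ---\\
Proposition~\ref{prop:det} & $8d\log(3T)+4$ & deterministic & ---\\
\hline
\end{tabular}
\caption{Upper bounds with one-bit feedback. A dash means that no polynomial bound is claimed.}
\label{tab:results}
\end{table}

\paragraph{The plank conjecture.} Theorem~\ref{thm:planks} gives, for each $d\ge3$, a sequence of planks with infinite total width whose translates cannot cover even the unit ball. The Makai--Pach conjecture therefore holds exactly when $d\le2$.

We leave two questions open: whether the optimal tail bound can be attained in polynomial time, and what $\mathcal R$ is when $d=2$ or $T<d^5$.

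\subsection{Our Techniques}

\subsubsection{Our Algorithms}

Both randomized algorithms predict an interval of acceptable prices. When the interval is long compared with the current uncertainty, they post its midpoint, and a failure certifies a large prediction error. Otherwise they post a random price and update only after a trade.

A trade well outside the predicted interval again certifies an error. A trade inside it certifies none, but the algorithm bets that its prediction was good and reduces its uncertainty. This bet loses only if the true interval extends beyond the predicted one. In that case some outside prices also trade, and we give them enough probability to recover the loss.

The efficient algorithm keeps these accounts with the quadratic potential of~\cite{CFG26b}. One losing bet can change that potential by much more than a constant, which obstructs a sharp tail bound. For high probability we replace it by a forecaster of the distances $|S_t-q|$ and $|B_t-q|$, against which every bet has bounded payoff.

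\subsubsection{Lower Bounds via an Entropy Potential}

The adversary keeps a probability measure on the candidates not yet excluded. This measure minimizes relative entropy plus a penalty on its one-dimensional marginals, viewed at a coarse resolution. Because it is a minimizer, deleting any set of small mass $\alpha$ raises the minimum by only $O(\alpha)$. In dimension at least three, a Fourier estimate shows that a typical marginal has no large peaks at finer resolutions either. In a typical direction, therefore, every plank of width $\delta$ has mass $O(\delta)$, wherever the broker places it.

\subsection{Related Work}

Regret in bilateral trade was introduced by Cesa-Bianchi et al.~\cite{CCC21}, and the contextual model by Gaucher et al.~\cite{GBC25}. Posting random prices and updating only after trades appears in~\cite{CFG26a}. The work closest to ours is~\cite{CFG26b}. From it we take the quadratic potential, the reduction of a rank-one update to a scalar inequality (used there for contextual search), and the distinction between separated and overlapping predictions.

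In contextual search the feedback reveals the sign of the error. There, regret $O(\sqrt d)$ is attainable deterministically in polynomial time, by the revocation method of Gupta et al.~\cite{GGL26} and its extension by Sakaue~\cite{Sak26b}. Theorem~\ref{thm:main} shows that bilateral trade admits no deterministic analogue. Our forecaster runs matrix multiplicative weights~\cite{AHK12} on polynomial features of many degrees. This idea is due to Sakaue~\cite{Sak26a}, who used it for online inverse optimization and credits the multiscale weighting to Dewasurendra. We use different matrices and weights, chosen to allow bets in both directions on a distance.

Kupavskii and Pach~\cite{KP17} proved the plank conjecture for nonincreasing widths satisfying $\limsup_n(w_1+\dots+w_n)/\log(1/w_n)>0$. Our deterministic algorithm is a weighted form of their greedy covering. They list the three-dimensional problem as open in~\cite{KP26}. Our Fourier estimate is the classical smoothing estimate for the Radon transform, which rules out null sets in $\R^3$ containing a plane in every direction~\cite{Fal80,OS82}.

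\subsection{Notation}

We write $\norm\cdot$ for the Euclidean norm, $\norm{\bz}_A^2=\bz^\top A\bz$, and $|I|$ for the length of an interval, with $|\emptyset|=0$. The positive and negative parts of $a$ are $a_+$ and $a_-$. Logarithms are natural. As in~\cite{CFG26b}, a context may depend on all earlier rounds, but not on the broker's fresh randomness. We write $\E_t$ for expectation given the past and $\bx_t$, and drop the index $t$ within a round. Operation counts refer to exact real arithmetic, including square roots and uniform sampling.

\section{Efficient Bilateral Trade}

The algorithm stores centers $\bm_S,\bm_B\in\R^d$ and one matrix $R\succ0$ shared by both agents. For a context $\bx\ne0$, put
\[
 m_S=\bx^\top\bm_S,\quad m_B=\bx^\top\bm_B,\quad r=\norm{R\bx},\quad a=\bx^\top R\bx,\quad
 \bar m=\frac{m_S+m_B}2,\quad h=\frac{m_B-m_S}{2r}.
\]
Note that $0<a\le r$. For $\kappa>-1$, the \emph{move} $(\kappa,y_S,y_B)$ is the update
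\begin{equation}\label{eq:move}
 R^+=R-\frac{\kappa\,R\bx\bx^\top R}{r+\kappa a},\qquad
 \bm_S^+=\bm_S-y_SR^+\bx,\qquad \bm_B^+=\bm_B+y_BR^+\bx .
\end{equation}
The Sherman--Morrison formula gives $(R^+)^{-1}=R^{-1}+\kappa\bx\bx^\top/r$, which is positive definite because $1+\kappa a/r>0$.

\begin{algorithm}[H]
\caption{Efficient Bilateral Trade}\label{alg:efficient}
Start with $\bm_S=\bm_B=0$ and $R=I/\sqrt d$. If $\bx=0$, post any price. Otherwise:
\begin{enumerate}
\item If $h>4/3$, post $\bar m$. After a \emph{failure}, make the move $(-1/9,-h/9,-h/9)$.
\item If $h\le4/3$, choose a row below with probability $\text{weight}/342$ and post its price. After a \emph{trade}, make its move. Here $\zeta$ is uniform on $[-3/2,3/2]$, and $\xi$ has density $1/(6\xi^2)$ on $[1/6,\infty)$.
\[
\begin{array}{lrll}
\text{row}&\text{weight}&\text{price}&\text{move}\\\hline
\text{center}&108&\bar m+r\zeta&(1/9,-h/9,-h/9),\text{ only if }|\zeta|\le h+1/6\\
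\text{seller tail}&12&m_S-r\xi&(0,\xi,0)\\
\text{seller check 1}&69&m_S-r/6&(0,1/3,0)\\
\text{seller check 2}&36&m_S-r&(-1/3,2/3,0)\\
\text{buyer tail}&12&m_B+r\xi&(0,0,\xi)\\
\text{buyer check 1}&69&m_B+r/6&(0,0,1/3)\\
\text{buyer check 2}&36&m_B+r&(-1/3,0,2/3)
\end{array}
\]
\end{enumerate}
In all other cases the state is unchanged.
\end{algorithm}

\begin{theorem}[Efficient Bilateral Trade]\label{thm:efficient}
For all $d,T\ge1$, every hidden pair, and every context strategy, Algorithm~\ref{alg:efficient} has $\E\Reg_T\le684\sqrt d$. It uses $O(d^2)$ storage and $O(d^2)$ operations per round.
\end{theorem}

\begin{proof}
Consider the nonnegative potential
\[
 \Phi=\Tr R+\tfrac12\norm{\bs-\bm_S}_{R^{-1}}^2+\tfrac12\norm{\bb-\bm_B}_{R^{-1}}^2 ,
\]
whose initial value is at most $2\sqrt d$. Appendix~\ref{app:efficient} proves the following.

\begin{lemma}[One-round decrease]\label{lem:drift}
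In every round, $\E_t\ell_t\le342\,(\Phi_t-\E_t\Phi_{t+1})$.
\end{lemma}

Taking expectations and summing gives $\E\Reg_T\le342\,\Phi_1\le684\sqrt d$. A round needs at most two matrix--vector products and one rank-one update. The variable $\xi$ is sampled as $1/(6U)$ with $U$ uniform on $(0,1]$.
\end{proof}

\begin{remark}[Bayesian guarantee]
Suppose $(\bs,\bb)$ has a prior with marginal covariances $\Sigma_S,\Sigma_B$ whose sum is nonsingular. Start from the prior means and $R=((\Sigma_S+\Sigma_B)/2)^{1/2}$, so that $\E\Phi_1=2\Tr R$. Lemma~\ref{lem:drift} uses no bound on $\bs$ or $\bb$. By subadditivity of $\Tr\sqrt{\cdot}$, the expected regret is at most $484(\Tr\sqrt{\Sigma_S}+\Tr\sqrt{\Sigma_B})$. This recovers the Bayesian rate of~\cite{CFG26b} from two moments, without computing a posterior.
\end{remark}

\section{Bilateral Trade with High Confidence}

\subsection{Randomized Brokers}

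We first describe a forecaster for a single hidden vector $\bz\in\Ball^d$. It announces predictions, and its user may bet against them. The forecaster sees only the contexts and the bets. Each bet earns a \emph{credit}, which depends on $\bz$ and appears only in the analysis. For $0<u\le2$, define
\[
 \beta(u)=\min\Bigl\{(2/u)^{1/2},\ \max\bigl\{(u\sqrt d)^{1/2},(u\sqrt d)^{-1/2}\bigr\}\Bigr\}\ge1 .
\]
Bounding $1/\beta$ by the sum of the two reciprocals gives
\begin{equation}\label{eq:beta}
 \int_0^2\frac{du}{u\beta(u)}\le\int_0^2\frac{(u/2)^{1/2}}u\,du+\int_0^\infty\frac{\min\{y^{1/2},y^{-1/2}\}}y\,dy=6 .
\end{equation}

\begin{lemma}[Distance forecaster]\label{lem:forecaster}
There are absolute constants $K\ge8$ and $c_0,M>0$, and a deterministic forecaster with the following properties. Given a context $\bx$, it outputs a continuous function $D:[-1,1]\to(0,\infty)$. Let $m$ be the least minimizer of $D$, let $r=D(m)$, and let $Z=\bx^\top\bz$. The user then either places no bet, for credit $\Gamma=0$, or places one of the following bets, where $q\in[-1,1]$, $0<\theta\le1$, and $Kr\le u\le2$:
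\begin{align*}
 \mathsf{Up}(q,\theta):&\quad\Gamma\ge\theta\bigl(|Z-q|-(1+\theta)D(q)\bigr),\\
 \mathsf{Down}(q,\theta):&\quad\Gamma\ge\theta\bigl((1-\theta)D(q)-|Z-q|\bigr),\\
 \mathsf{Far}(u):&\quad\Gamma\ge c_0u\beta(u)\quad\text{whenever }|Z-m|\ge u.
\end{align*}
For every $\bz\in\Ball^d$ and every sequence of contexts and bets, $|\Gamma_t|\le M$ and $\sum_{t\le T}\Gamma_t\le M\sqrt d$.
\end{lemma}

The proof is in Appendix~\ref{app:forecaster}. Fix the constants
\[
 \epsilon=\frac1{200K},\qquad\theta_1=\frac{\epsilon}{4K},\qquad\theta_2=\frac{\theta_1\epsilon}{8K}.
\]

\begin{algorithm}[H]
\caption{High-Confidence Bilateral Trade}\label{alg:tail}
Run one forecaster for $\bs$, with outputs $D,m,r$, and one for $-\bb$, with outputs $D',m',r'$. In each round let $g=-m'-m$.
\begin{enumerate}
\item If $g\ge K(r+r')$, post $(m-m')/2$. After a failure, bet $\mathsf{Up}(m,1)$ and $\mathsf{Up}(m',1)$ against the respective forecasters.
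\item Otherwise choose an agent and one of two probes, uniformly at random. The seller's probes are as follows.
\begin{itemize}
\item \emph{Far probe.} Draw $u\in(0,2]$ with density proportional to $1/(u\beta(u))$ and post $m-u$. If trade occurs and $u\ge Kr$, bet $\mathsf{Far}(u)$.
\item \emph{Near probe.} Let $\mu=\max_{q\in[-1,1]}\{q-(1+\theta_1)D(q)\}$, with least maximizer $q^*$. Post a uniform $p\in[m-Kr,m+Kr]$. If trade occurs, bet $\mathsf{Up}(q^*,\theta_1)$ when $p<\mu-\epsilon r$, and $\mathsf{Down}(p,\theta_2)$ otherwise.
\end{itemize}
The buyer's probes use the second forecaster and post the negative of the indicated price.
\end{enumerate}
\end{algorithm}

A price that trades lies in $[-1,1]$, so all these bets are allowed.

\begin{theorem}[High-Confidence Bilateral Trade]\label{thm:tail}
There are absolute constants $c,C>0$ such that, for all $d,T\ge1$, every hidden pair, and every context strategy, Algorithm~\ref{alg:tail} satisfies
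\[
 \E\exp(c\,\Reg_T)\le\exp(C\sqrt d).
\]
Hence $\Reg_T\le(C\sqrt d+\log(1/\eta))/c$ with probability at least $1-\eta$. The algorithm needs neither $T$ nor $\eta$.
\end{theorem}

\begin{proof}
Let $\Gamma_t$ now denote the total credit from both forecasters in round $t$. Appendix~\ref{app:moment} proves the following.

\begin{lemma}[One-round exponential bound]\label{lem:moment}
For absolute constants $c,\lambda>0$, every round satisfies $\E_t\exp(c\ell_t-\lambda\Gamma_t)\le1$.
\end{lemma}

Iterating gives $\E\exp(c\,\Reg_T-\lambda\sum_t\Gamma_t)\le1$. By Lemma~\ref{lem:forecaster}, $\sum_t\Gamma_t\le2M\sqrt d$ on every run, so we may take $C=2\lambda M$. The tail bound follows from Markov's inequality.
\end{proof}

\subsection{Deterministic Brokers}

\begin{proposition}\label{prop:det}
For all $d,T\ge1$, a deterministic broker that knows $T$ can ensure $\Reg_T\le8d\log(3T)+4$.
\end{proposition}

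\begin{proof}
Take a $(1/T)$-net of $\Ball^d$ with at most $(3T)^d$ points, and give weight one to each pair $(\bs',\bb')$ of net points. In round $t$ the pair proposes the possibly empty interval
\[
 I_t=[\bx_t^\top\bs'+1/T,\ \bx_t^\top\bb'-1/T]\subseteq[-1,1].
\]
Post a price proposed by the largest total weight. Comparison with a uniform price in $[-1,1]$ shows that this weight is at least the weighted sum of the numbers $|I_t|/2$. After a trade, change nothing. After a failure, delete the pairs that proposed the price and multiply each remaining weight by $1+|I_t|/2$. The total weight never increases.

The pair that approximates $(\bs,\bb)$ has $I_t\subseteq[S_t,B_t]$ and $|I_t|\ge G_t-4/T$. It is never deleted, and each failure multiplies its weight by at least $e^{|I_t|/4}$. The sum of its $|I_t|$ over failed rounds is therefore at most $8d\log(3T)$.
\end{proof}

\section{Lower Bounds}

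Let $k=d-1\ge2$, and let $\nu$ be the uniform probability measure on $\Omega=[0,1]\times\Ball^k$. For $\bv\in\Ball^k$, define $Z_{\bv}(y,\bu)=y+\bv^\top\bu$. We write $\E_{\bv}$ for the average over a uniform $\bv\in\Ball^k$. Both results of this section rest on the next lemma, proved in Appendix~\ref{app:entropy}.

\begin{lemma}[Entropy potential]\label{lem:entropy}
There is an absolute constant $C_1\ge1$ with the following property. Suppose that $\Lambda\ge1$ and the positive integer $N$ satisfy
\begin{equation}\label{eq:N}
 4\pi(2k)^ke^{2\Lambda}\le N^{k-1}.
\end{equation}
Then there is a function $\cE$ from Borel subsets of $\Omega$ to $[0,\infty]$, with $\cE(\Omega)\le3\Lambda/2$, such that every $A$ with $\cE(A)\le2\Lambda$ carries a probability measure $\mu_A$ and satisfies:
\begin{enumerate}
\item[(i)] $\nu(A)\ge e^{-2\Lambda}$.
\item[(ii)] $\E_{\bv}H_A(\bv)\le C_1$, where $H_A(\bv)=\sup_I\mu_A(Z_{\bv}\in I)/|I|$ and $I$ ranges over intervals of positive length.
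\item[(iii)] $\cE(A\setminus P)\le\cE(A)+3\mu_A(P)$ for every Borel set $P$ with $\mu_A(P)\le1/(2\Lambda N^2)$.
\end{enumerate}
\end{lemma}

A plank $\{Z_{\bv}\in I\}$ with $|I|=\delta$ is contained in a plank $\{j\delta\le Z_{\bv}\le(j+2)\delta\}$ with $j=\lfloor\min I/\delta\rfloor$. We call the latter its \emph{rounding}. For fixed $\bv$ and $\delta$, only finitely many roundings meet $\Omega$.

\subsection{Bilateral Trade}

\begin{theorem}[Lower bound on the tail]\label{thm:lower}
There are absolute constants $c,T_0>0$ such that the following holds for $d\ge3$, $T\ge\max\{d^5,T_0\}$, and $1\le\Lambda\le(d\log T)/300$. Against every broker, some fixed hidden pair and some context strategy give
\[
 \Prob(\Reg_T\ge c\Lambda)\ge e^{-2\Lambda}.
\]
\end{theorem}

\begin{proof}
\emph{Parameters.} Set $N=\lceil(T/d^2)^{2/5}\rceil$, so that $N\ge d^{6/5}$ and $N\ge T^{6/25}$. If $k\ge12$, then $N^{k-1}/k^k\ge N^{k/6-1}\ge N^{k/12}$. If $2\le k<12$, then $N^{k-1}/k^k\ge N^{k/2}/12^k$. In both cases, for $T_0$ large enough,
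\[
 \frac{N^{k-1}}{4\pi(2k)^k}\ge\Bigl(\frac{N^{1/12}}{96}\Bigr)^k\ge T^{k/100}\ge e^{2\Lambda}.
\]
Thus \eqref{eq:N} holds. Since $(T/d^2)^{1/5}\ge T^{3/25}\ge\log^2T$ for large $T$, we also have $\Lambda^2N^2\le T$.

\emph{The instances.} Let $\delta=\Lambda/(12C_1T)\le1$. A point $(y,\bu)\in\Omega$ and a direction $\bv\in\Ball^k$ define
\[
 \bs=(y,\bu)/3,\qquad\bb=(y+\delta,\bu)/3,\qquad\bx=(1,\bv)/2,
\]
all in $\Ball^d$. The gain is always $\delta/6$, and the price $p$ trades exactly when $Z_{\bv}(y,\bu)\in[6p-\delta,6p]$.

\emph{The context strategy.} Start from $A_0=\Omega$. In round $t$, use (ii) to choose $\bv_t$ with $H_{A_{t-1}}(\bv_t)\le C_1$. After seeing $p_t$, let $P_t$ be the rounding of $\{Z_{\bv_t}\in[6p_t-\delta,6p_t]\}$, and set $A_t=A_{t-1}\setminus P_t$. Then
\[
 \mu_{A_{t-1}}(P_t)\le2C_1\delta=\frac{\Lambda}{6T}\le\frac1{2\Lambda N^2}.
\]
By (iii) and induction, $\cE(A_t)\le3\Lambda/2+t\Lambda/(2T)\le2\Lambda$ for $t\le T$. So the strategy is well defined for every price sequence. Only finitely many sets $A_t$ can occur, so it is also measurable.

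Run the broker against this strategy and answer ``no trade'' in every round. By (i), $\nu(A_T)\ge e^{-2\Lambda}$ for every value of the broker's random seed. By Fubini's theorem, some fixed $(y,\bu)$ belongs to $A_T$ with probability at least $e^{-2\Lambda}$. On that event all the answers are correct for the corresponding hidden pair. The run then coincides with the true run, and $\Reg_T=T\delta/6=\Lambda/(72C_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Theorem~\ref{thm:tail} and Proposition~\ref{prop:det}.

For the term $\sqrt d$ we use the coordinate instance of~\cite{CFG26a,CFG26b}. Draw the pairs $(\sqrt d\,s_j,\sqrt d\,b_j)$ independently and uniformly from $\{(0,1/3),(2/3,1)\}$, and present the $d$ basis vectors. Given the past, each of these rounds fails with probability at least $1/2$, at cost $1/(3\sqrt d)$. The number of failures stochastically dominates a binomial variable with parameters $d$ and $1/2$. So $\Prob(\Reg_T\ge\sqrt d/6)\ge1/2$ for some fixed pair, and $\mathcal R\ge\sqrt d/6$.

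Now put $\Lambda=\min\{\log(1/\eta),d\log T\}/300$. If $\Lambda<1$ or $T<T_0$, then $\Lambda=O(1)$ and the preceding bound suffices. Otherwise $e^{-2\Lambda}>\eta$, so Theorem~\ref{thm:lower} gives $\mathcal R\ge c\Lambda$. The deterministic lower bound follows from the case $\eta=0$.
\end{proof}

\subsection{Translative Plank Covering}

In the covering problem all directions are known in advance. We handle this by replacing each adaptive direction with a large fixed batch of directions.

\begin{theorem}[The Makai--Pach conjecture is false]\label{thm:planks}
For every $d\ge3$ there is a sequence of planks in $\R^d$, with infinite total width, such that no choice of one translate of each plank covers $\Ball^d$.
\end{theorem}

\begin{proof}
\emph{Finite families.} Fix any $\Lambda\ge1$. Choose $N$ satisfying \eqref{eq:N} and an integer $T\ge\Lambda^2N^2$, and let $\delta=\Lambda/(24C_1T)$. We construct $T$ finite batches of planks. Let $\mathcal A_t$ be the collection of all sets obtained by translating the planks of the first $t$ batches arbitrarily and deleting their roundings from $\Omega$. This collection is finite. We maintain
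\[
 \cE(A)\le3\Lambda/2+t\Lambda/(2T)\qquad\text{for all }A\in\mathcal A_t,
\]
which holds for $\mathcal A_0=\{\Omega\}$.

Suppose $t-1$ batches are fixed. Apply the law of large numbers to the finitely many integrable functions $H_A$, $A\in\mathcal A_{t-1}$. By (ii), there are $n$ and $\bv_1,\dots,\bv_n\in\Ball^k$ such that
\[
 \frac1n\sum_{i=1}^nH_A(\bv_i)\le2C_1\qquad\text{for all }A\in\mathcal A_{t-1}.
\]
Batch $t$ consists of the planks $\{0\le Z_{\bv_i}\le\delta/n\}$. However they are translated, the union $P$ of their roundings has $\mu_A(P)\le4C_1\delta=\Lambda/(6T)$ for every $A\in\mathcal A_{t-1}$. Property (iii) now gives the invariant for $\mathcal A_t$.

By (i), every set in $\mathcal A_T$ is nonempty, so translates of these planks never cover $\Omega$. Since $\norm{(1,\bv)}\le2$, their total width is at least $T\delta/2=\Lambda/(48C_1)$. This can be made arbitrarily large.

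\emph{An infinite sequence.} The passage from finite families to a sequence is due to Ruzsa (see~\cite{KP17}); we include an argument. Let $\rho>0$. By rescaling, some finite family of total width at least $2$ cannot be translated to cover a ball of radius $\rho/2$. Halve all its widths. Call the resulting family $\mathcal P_\rho$, and let $w$ be its least width.

Take any translates of the planks of $\mathcal P_\rho$ and any closed ball $Q$ of radius $\rho$. Even after each translate is doubled about its central hyperplane, some point within $\rho/2$ of the center of $Q$ is uncovered. Hence $Q$ contains a closed ball of radius $\rho'=\min\{\rho,w\}/2$ that misses all the undoubled translates. The radius $\rho'$ does not depend on $Q$ or on the translations.

Put $\rho_1=1$ and $\rho_{j+1}=\rho_j'$, and concatenate the families $\mathcal P_{\rho_j}$. Each has total width at least one. For any translations we obtain nested closed balls inside $\Ball^d$, the $j$-th of which misses the $j$-th family. A point in their intersection is uncovered.
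\end{proof}

\appendix

\section{Supporting Proofs for the Efficient Algorithm}\label{app:efficient}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Assume $\bx\ne0$, since otherwise both sides vanish. Put $u=(m_S-S)/r$ and $v=(B-m_B)/r$. In the coordinate $(p-\bar m)/r$, the prices that trade form the interval $I=[-h-u,\,h+v]$, and $|I|=G/r$.

\emph{Reduction to a scalar inequality.} Write $\tau=a/r\in(0,1]$. Expanding \eqref{eq:move} gives
\[
 \Tr R-\Tr R^+=\frac{r\kappa}{1+\kappa\tau},\qquad
 \norm{\bb-\bm_B^+}_{(R^+)^{-1}}^2-\norm{\bb-\bm_B}_{R^{-1}}^2
 =r\Bigl(\kappa v^2-2y_Bv+\frac{y_B^2\tau}{1+\kappa\tau}\Bigr).
\]
The seller satisfies the second identity with $u,y_S$ in place of $v,y_B$. On $(0,1]$, the function $\kappa/(1+\kappa\tau)$ is nonincreasing in $\tau$, and $\tau/(1+\kappa\tau)$ is increasing. Hence every move satisfies $\Phi-\Phi^+\ge r\Delta$, where
\begin{equation}\label{eq:Delta}
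 \Delta=y_Su+y_Bv-\frac\kappa2(u^2+v^2)+\frac{\kappa-(y_S^2+y_B^2)/2}{1+\kappa}.
\end{equation}
We set $\Delta=0$ when no move is made.

\emph{Separated case: $h>4/3$.} A trade causes no loss and no move. After a failure, $u<-h$ or $v<-h$; by symmetry assume $u<-h$. Then \eqref{eq:Delta} gives
\[
 \Delta=\frac{(u-h)^2+(v-h)^2}{18}-\frac{1+h^2}8
 \ge\frac{7h^2-9+4(v-h)^2}{72}\ge\frac{h^2+4(v-h)^2}{72}.
\]
The number $g=2h+|v-h|$ is at least $\max\{1,|I|\}$. Cauchy--Schwarz gives $g^2\le\frac{17}4(h^2+4(v-h)^2)$. Therefore $\Delta\ge g^2/306\ge|I|/306$, and $\ell\le306(\Phi-\Phi^+)$.

\emph{Overlapping case: $h\le4/3$.} The \emph{contribution} of a row is its weight times the expected value of $\Delta$ when that row is chosen. The weights sum to $342$, so it suffices to show that the contributions sum to at least $|I|$. Let $\rho=h+1/6\le3/2$ and $J=I\cap[-\rho,\rho]$, with $J=\emptyset$ if $\rho<0$.

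A trade in the seller's tail row implies $u\ge\xi$, so $\Delta=\xi u-\xi^2/2\ge\xi^2/2$. Since $12\cdot\frac1{6\xi^2}\cdot\frac{\xi^2}2=1$, this row contributes at least $|I\cap(-\infty,-\rho]|$. Likewise the buyer's tail row contributes at least $|I\cap[\rho,\infty)|$. Together they contribute at least $|I|-|J|$.

The seller's two checks can trade only if $u\ge1/6$ and $u\ge1$, respectively. When they trade, \eqref{eq:Delta} gives
\[
 \Delta=\frac{u-1/6}3\qquad\text{and}\qquad\Delta=\frac{(u-1)(u+5)+v^2}6 .
\]
Thus all four checks have nonnegative contributions, and we are done if $J=\emptyset$.

Suppose $J\ne\emptyset$, and put $F(u)=(u-1/6)_+(u+17/6)$. Now $h+v\ge-\rho$, so the buyer accepts both of the seller's check prices. These two rows contribute at least
\[
 23(u-1/6)_++6(u-1)_+(u+5)\ge6F(u).
\]
The inequality holds because $6F(u)=23(u-1/6)+6(u-1)(u-1/6)$ for $u\ge1/6$. In the same way, the buyer's checks contribute at least $6F(v)$.

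The center row makes its move exactly when $\zeta\in J$, and then
\[
 \Delta=\frac{1+h^2}{10}-\frac{(h+u)^2+(h+v)^2}{18}.
\]
Since $J\neq\emptyset$, we have $h+u\ge-\rho$. So $(h+u)^2\le\rho^2$ if $u\le1/6$. If $u>1/6$, then $(h+u)^2-\rho^2=(u-1/6)(u+1/6+2h)\le F(u)$. The same bounds hold for $v$, and hence
\[
 \Delta\ge\frac{1+h^2}{10}-\frac{(h+1/6)^2}9-\frac{F(u)+F(v)}{18}\ge\frac1{36}-\frac{F(u)+F(v)}{18}.
\]
The last step holds because the function of $h$ is concave and takes the values $37/360$ and $1/36$ at the ends of $[-1/6,4/3]$. As $|J|\le3$, the center row contributes
\[
 36|J|\Delta\ge|J|-6F(u)-6F(v).
\]
Adding the seven contributions gives at least $|I|$.
\end{proof}

\section{Supporting Proofs for the High-Confidence Algorithm}

\subsection{Proof of Lemma~\ref{lem:forecaster}}\label{app:forecaster}

\emph{Distances as sums of projections.} Define $\gamma_n>0$ by $2-2\sqrt{1-y}=\sum_{n\ge1}\gamma_ny^n$ on $[0,1]$. Then $\sum_n\gamma_n=2$ and $\gamma_n=\Theta(n^{-3/2})$. For $q\in[-1,1]$ it follows that
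\begin{equation}\label{eq:series}
 |Z-q|=\sum_{n\ge1}\gamma_nL_n(q),\qquad L_n(q)=1-\bigl(1-(Z-q)^2/4\bigr)^n .
\end{equation}
Consider the following unit vectors in $\R^{d+3}$, whose inner product is $(Z-q)/2$:
\[
 \phi=\tfrac1{\sqrt2}\bigl(1,\bz,\sqrt{1-\norm{\bz}^2},0\bigr),\qquad
 a_q=\tfrac1{\sqrt2}\bigl(-q,\bx,0,\sqrt{2-q^2-\norm{\bx}^2}\bigr).
\]
Let $\mathcal H_n$ be the space of symmetric tensors in $(\R^{d+3})^{\otimes n}$. Its dimension is $d_n=\binom{n+d+2}n$. The orthogonal projection $I-(I-a_qa_q^\top)^{\otimes n}$ commutes with permutations of the factors, so it restricts to an orthogonal projection $\Pi_n(q)$ on $\mathcal H_n$. This operator does not depend on $\bz$, and
\[
 \langle\phi^{\otimes n},\Pi_n(q)\phi^{\otimes n}\rangle=L_n(q).
\]

\emph{Weights.} Put $w_n=2\gamma_n\beta(2/\sqrt n)\ge\gamma_n$. We claim that
\begin{equation}\label{eq:weights}
 \sum_nw_n=O(1),\qquad\sum_nw_n\log d_n=O(\sqrt d).
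\end{equation}
The first bound follows from $\beta(2/\sqrt n)\le n^{1/4}$. For the second, consider the block $2^jd\le n<2^{j+1}d$, where $j\in\mathbb Z$. On this block,
\[
 \sum_n\gamma_n=O\bigl((2^jd)^{-1/2}\bigr),\qquad
 \beta(2/\sqrt n)=O(2^{|j|/4}),\qquad
 \log d_n=O\bigl((1+|j|)\,d\min\{1,2^j\}\bigr).
\]
The last estimate uses $\binom ab\le(ea/b)^b$ with $b=\min\{n,d+2\}$. The block contributes $O(\sqrt d\,(1+|j|)2^{-|j|/4})$, and summing over $j$ proves \eqref{eq:weights}.

\emph{The forecaster.} It keeps a symmetric operator $A_n$ on each $\mathcal H_n$, initially zero, and announces
\[
 D(q)=\sum_n\gamma_n\widehat L_n(q),\qquad
 \widehat L_n(q)=\frac{\Tr(e^{A_n}\Pi_n(q))}{\Tr e^{A_n}}\in[0,1].
\]
The series converges uniformly, so $D$ is continuous. It is positive because $\widehat L_1>0$. A bet consists of a point $q$ and stakes $\sigma_n\in[-w_n,w_n]$. The forecaster responds by adding $(\sigma_n/w_n)\Pi_n(q)$ to $A_n$. The credit is defined as
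\[
 \Gamma=\sum_n\Bigl[\sigma_n\bigl(L_n(q)-\widehat L_n(q)\bigr)-\frac{\sigma_n^2}{w_n}\widehat L_n(q)\Bigr].
\]
In particular, $|\Gamma|\le2\sum_nw_n=O(1)$.

To bound the total credit, fix $n$ and let $\vartheta=\sigma_n/w_n\in[-1,1]$. The Golden--Thompson inequality states that $\Tr e^{X+Y}\le\Tr(e^Xe^Y)$ for symmetric $X,Y$. For a projection $\Pi$ we have $e^{\vartheta\Pi}=I+(e^\vartheta-1)\Pi$, and $e^\vartheta-1\le\vartheta+\vartheta^2$. So each bet increases $\log\Tr e^{A_n}$ by at most $(\vartheta+\vartheta^2)\widehat L_n(q)$. After $T$ rounds,
\[
 \sum_t\vartheta_tL_{n,t}(q_t)=\langle\phi^{\otimes n},A_n\phi^{\otimes n}\rangle
 \le\log\Tr e^{A_n}\le\log d_n+\sum_t(\vartheta_t+\vartheta_t^2)\widehat L_{n,t}(q_t).
\]
Multiplying by $w_n$ and summing over $n$ gives $\sum_t\Gamma_t\le\sum_nw_n\log d_n=O(\sqrt d)$.

\emph{The three bets.} The bets $\mathsf{Up}(q,\theta)$ and $\mathsf{Down}(q,\theta)$ use $\sigma_n=\theta\gamma_n$ and $\sigma_n=-\theta\gamma_n$, respectively. Their bounds follow from \eqref{eq:series} and $\sigma_n^2/w_n\le\theta^2\gamma_n$.

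The bet $\mathsf{Far}(u)$ uses $q=m$, with $\sigma_n=\beta(u)\gamma_n$ for $4/u^2\le n\le16/u^2$ and $\sigma_n=0$ otherwise. For these $n$ we have $2/\sqrt n\in[u/2,u]$. Since $\log\beta$ is $\frac12$-Lipschitz in $\log u$, it follows that $\sigma_n\le w_n$. The sum of $\gamma_n$ over these $n$ is at least $4c_0u$, for an absolute constant $c_0>0$. If $|Z-m|\ge u$, each of them has $L_n(m)\ge1-e^{-1}\ge1/2$. Therefore
\[
 \Gamma\ge\sum_n\sigma_n\bigl(L_n(m)-2\widehat L_n(m)\bigr)\ge\beta(u)(2c_0u-2r)\ge c_0u\beta(u),
\]
where the last step uses $u\ge Kr$ with $K=\max\{8,2/c_0\}$.\qed

\subsection{Proof of Lemma~\ref{lem:moment}}\label{app:moment}

Set $\lambda=1/(6M)$.

\emph{Separated case: $g\ge K(r+r')$.} After a trade, $\ell=\Gamma=0$. After a failure, the total error $E=|S-m|+|B+m'|$ is at least $g/2$, so $G\le g+E\le3E$. Also
\[
 \Gamma\ge E-2(r+r')\ge E-g/4\ge E/2 .
\]
Thus $\Gamma\ge\ell/6$ always, and any $c\le\lambda/6$ works.

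\emph{Overlapping case: $g<K(r+r')$.} We show that, for an absolute constant $c_1>0$,
\begin{equation}\label{eq:credit}
 \E_t\Gamma_+\ge c_1G,\qquad\E_t\Gamma_-\le\tfrac12\E_t\Gamma_+ .
\end{equation}
This suffices. At most one bet is placed, so $|\Gamma|\le M$. Using $e^{-y}\le1-y+y^2$ for $|y|\le1$, we get
\[
 \E_te^{-\lambda\Gamma}\le1-\tfrac\lambda2\E_t\Gamma_++\tfrac32\lambda^2M\,\E_t\Gamma_+
 =1-\tfrac\lambda4\E_t\Gamma_+\le e^{-\lambda c_1G/4}.
\]
Since $\ell\le G$, the lemma follows with $c=\lambda\min\{1/6,c_1/4\}$.

In the seller's far probe, a trade at $m-u$ implies $m-S\ge u$. Its credit is therefore nonnegative. By \eqref{eq:beta} and $m-S\le2$, its expected credit is at least
\[
 \tfrac{c_0}6\,\bigl|[S,B]\cap(-\infty,m-Kr]\bigr| .
\]

For the seller's near probe, let $J=[S,B]\cap[m-Kr,m+Kr]$, and let $\Gamma(p)$ be the credit at a price $p\in J$. We claim that
\begin{equation}\label{eq:near}
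 \int_J\Gamma_+\ge\frac{\theta_2r|J|}{32K},\qquad\int_J\Gamma_-\le\frac12\int_J\Gamma_+ .
\end{equation}
Assume $J\ne\emptyset$ and put $\tau=\mu-\epsilon r$. Taking $q=m$ in the definition of $\mu$ gives $\mu\ge m-2r$. In particular, $\mu-2\epsilon r\ge m-Kr$, and $p-\mu\le2Kr$ for $p\in J$. For $p\in J$ with $p<\tau$, the $\mathsf{Up}$ bet gives
\begin{equation}\label{eq:up}
 \Gamma(p)\ge\theta_1\bigl(q^*-S-(1+\theta_1)D(q^*)\bigr)=\theta_1(\mu-S)\ge\theta_1\epsilon r\ge\theta_2r .
\end{equation}
For $p\in J$ with $p\ge\tau$, we have $(1-\theta_2)D(p)\ge r/2$. The definition of $\mu$ also gives
\[
 (1-\theta_2)D(p)\ge\frac{1-\theta_1}{1+\theta_1}(p-\mu)_+\ge p-\mu-4K\theta_1r=p-\mu-\epsilon r .
\]
So the $\mathsf{Down}$ bet gives
\begin{equation}\label{eq:down}
 \Gamma(p)\ge\theta_2\max\{r/2-(p-S),\ S-\mu-\epsilon r\}.
\end{equation}
If $J\subseteq(-\infty,\tau)$, then \eqref{eq:near} follows from \eqref{eq:up}. Otherwise there are two cases.
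\begin{itemize}
\item Suppose $S\ge\mu-2\epsilon r$. Then the left endpoint of $J$ is $S$. By \eqref{eq:up} and \eqref{eq:down}, $\Gamma\ge\theta_2r/4$ on the initial part of $J$ of length $\min\{|J|,r/4\}\ge|J|/(8K)$. Moreover, $\Gamma\ge-3\theta_2\epsilon r$ on all of $J$. Since $3\epsilon\le1/(64K)$, both inequalities in \eqref{eq:near} hold.
\item Suppose $S<\mu-2\epsilon r$. Then $J$ contains $[\mu-2\epsilon r,\tau)$. By \eqref{eq:up} and $|J|\le2Kr$,
\[
 \int_J\Gamma_+\ge\theta_1\epsilon r(\mu-S)\ge2\theta_1\epsilon^2r^2\ge\frac{\theta_2r|J|}{25K}.
\]
By \eqref{eq:up} and \eqref{eq:down}, $\Gamma_-\le2\theta_2(\mu-S)$ on $J$. Hence $\int_J\Gamma_-\le4K\theta_2r(\mu-S)=\frac12\theta_1\epsilon r(\mu-S)$.
\end{itemize}
This proves \eqref{eq:near}. Dividing by $2Kr$ turns these integrals into expectations for the near probe.

Thus each of the seller's probes satisfies the second inequality in \eqref{eq:credit}, and together they have expected positive credit at least a constant times $|[S,B]\cap(-\infty,m+Kr]|$. Replacing $(S,B)$ by $(-B,-S)$ gives the same conclusions for the buyer, with $|[S,B]\cap[-m'-Kr',\infty)|$. The two half-lines cover $\R$ because $g<K(r+r')$. Averaging over the four probes proves \eqref{eq:credit}.\qed

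\section{Supporting Proofs for the Lower Bounds}\label{app:entropy}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
\emph{The potential.} For a vector $a$, define
\[
 \smax(a)=\max_w\bigl\{\langle w,a\rangle+\tfrac12(1-\norm w^2)\bigr\},
\]
where $w$ ranges over the probability simplex. This function is convex and satisfies $\max_ja_j\le\smax(a)\le\max_ja_j+\frac12$. Its gradient is the Euclidean projection of $a$ onto the simplex. In particular, the gradient is a probability vector and is $1$-Lipschitz.

For a probability density $f$ with respect to $\nu$, define the histogram $a_{\bv}(f)$ by
\[
 a_{\bv}(f)_j=N\int f\,\mathbf 1\{\lfloor NZ_{\bv}\rfloor=j\}\,d\nu,\qquad -N\le j\le2N .
\]
These bins cover the range $[-1,2]$ of $Z_{\bv}$ on $\Omega$. Put
\[
 \mathcal J(f)=\int f\log f\,d\nu+\Lambda\,\E_{\bv}\smax(a_{\bv}(f)),\qquad
 \cE(A)=\inf\{\mathcal J(f):f=0\text{ outside }A\}.
\]
Both terms of $\mathcal J$ are nonnegative. Under $\nu$, the coordinate $y$ is uniform on $[0,1]$ and independent of $\bu$. Hence $a_{\bv}(1)_j\le1$, and $\cE(\Omega)\le\mathcal J(1)\le3\Lambda/2$.

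Suppose $\cE(A)\le2\Lambda$. A minimizing sequence has bounded entropy, so it is uniformly integrable and has a subsequence converging weakly in $L^1$. The functional $\mathcal J$ is convex and lower semicontinuous in the $L^1$ norm, hence weakly lower semicontinuous. So a minimizer $f$ exists. Set $d\mu_A=f\,d\nu$.

\emph{Proof of (i).} The derivative of the second term of $\mathcal J$ at $f$ is the bounded nonnegative function
\[
 \psi(\bz)=\Lambda N\,\E_{\bv}\bigl[\nabla\smax(a_{\bv}(f))_{\lfloor NZ_{\bv}(\bz)\rfloor}\bigr].
\]
If $g$ is bounded and $\int gf\,d\nu=0$, then $f(1+\varepsilon g)$ is feasible for small $|\varepsilon|$. Differentiating at $\varepsilon=0$ gives $\int g(\log f+\psi)\,d\mu_A=0$. Therefore, for some constant $\kappa$,
\begin{equation}\label{eq:stationary}
 \log f+\psi=\kappa\qquad\mu_A\text{-almost everywhere}.
\end{equation}
Integrating against $\mu_A$ gives
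\[
 \kappa=\int f\log f\,d\nu+\Lambda\,\E_{\bv}\langle\nabla\smax(a_{\bv}(f)),a_{\bv}(f)\rangle\le\mathcal J(f)\le2\Lambda .
\]
Since $\psi\ge0$, we obtain $f\le e^{2\Lambda}$ almost everywhere. As $\int_Af\,d\nu=1$, this proves (i).

\emph{Proof of (ii).} Let $V$ be the volume of $\Ball^k$. An inscribed cube shows that $V\ge(2/\sqrt k)^k$. The Lebesgue density of $\mu_A$ is $f/V$, and its squared $L^2$ norm is at most $e^{2\Lambda}/V$. The characteristic function of $Z_{\bv}$ under $\mu_A$ is $\chi_{\bv}(t)=\widehat\mu_A(t,t\bv)$. The substitution $\boldsymbol\zeta=t\bv$ and Plancherel's theorem give
\[
 \E_{\bv}\int_\R|t|^k|\chi_{\bv}(t)|^2\,dt
 \le\frac1V\int_{\R^{k+1}}|\widehat\mu_A(t,\boldsymbol\zeta)|^2\,d\boldsymbol\zeta\,dt
 \le\frac{(2\pi)^{k+1}e^{2\Lambda}}{V^2}\le2\pi(2k)^ke^{2\Lambda}.
\]
Because $k\ge2$, we have $\int_{|t|>N}|t|^{-k}\,dt\le2N^{1-k}$. (This is the step that fails in the plane.) By Cauchy--Schwarz and \eqref{eq:N},
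\begin{equation}\label{eq:high}
 \E_{\bv}\int_{|t|>N}|\chi_{\bv}(t)|\,dt\le\bigl(4\pi(2k)^ke^{2\Lambda}N^{1-k}\bigr)^{1/2}\le1 .
\end{equation}
In particular, for almost every $\bv$ the function $\chi_{\bv}$ is integrable, and $Z_{\bv}$ has a continuous density $g_{\bv}$.

Fix a Schwartz function $\varphi$ with $0\le\widehat\varphi\le1$ and $\widehat\varphi=1$ on $[-1,1]$, and let $\varphi_N(s)=N\varphi(Ns)$. Splitting the convolution over the bins of the histogram gives
\[
 \norm{g_{\bv}*\varphi_N}_\infty\le C_0\max_ja_{\bv}(f)_j,\qquad
 C_0=\sup_{s\in\R}\sum_{j\in\mathbb Z}\ \sup_{s'\in[j,j+1]}|\varphi(s-s')|<\infty .
\]
Applying Fourier inversion to $g_{\bv}-g_{\bv}*\varphi_N$, we conclude that
\[
 H_A(\bv)\le\norm{g_{\bv}}_\infty\le C_0\max_ja_{\bv}(f)_j+\int_{|t|>N}|\chi_{\bv}(t)|\,dt .
\]
Finally, $\E_{\bv}\max_ja_{\bv}(f)_j\le\mathcal J(f)/\Lambda\le2$. Together with \eqref{eq:high}, this proves (ii) with $C_1=2C_0+1$.

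\emph{Proof of (iii).} Let $\alpha=\mu_A(P)\le1/(2\Lambda N^2)\le1/2$, and put $f'=f\,\mathbf 1_{\Omega\setminus P}/(1-\alpha)$. This density is feasible for $A\setminus P$. It satisfies $\int|f'-f|\,d\nu=2\alpha$, so $\norm{a_{\bv}(f')-a_{\bv}(f)}\le2N\alpha$ for every $\bv$. Also
\[
 \int f'\log f'\,d\nu=\int f'\log f\,d\nu+\log\frac1{1-\alpha}.
\]
Since $\nabla\smax$ is $1$-Lipschitz,
\[
 \mathcal J(f')-\mathcal J(f)\le\log\frac1{1-\alpha}+\int(f'-f)(\log f+\psi)\,d\nu+\frac\Lambda2(2N\alpha)^2 .
\]
The integral, taken over $\{f>0\}$, vanishes by \eqref{eq:stationary}. The other two terms add up to at most $2\alpha+2\Lambda N^2\alpha^2\le3\alpha$.
\end{proof}

\end{document}
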